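\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{nott}{Notation}

\begin{document}

\title{On the critical regularity for group actions on one-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated group that acts faithfully on the interval and on the circle by $C^r$ diffeomorphisms for every finite $r$, but not by $C^\infty$ diffeomorphisms. We also show that any two classes $C^r$ and $C^s$, $1\le r<s$, are distinguished by a finitely presented group. This answers two questions of Kim and Koberda.
\end{abstract}

\maketitle

\section{Introduction}

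Let $M$ be the interval $[0,1]$, the circle or the real line. For a real number $r\ge1$, let $\Diff^r_+(M)$ be the group of orientation preserving $C^{\lfloor r\rfloor}$ diffeomorphisms of $M$ whose derivative of order $\lfloor r\rfloor$ is locally H\"older with exponent $r-\lfloor r\rfloor$. To an abstract group $G$ we associate the set
$$\Reg_M(G)=\{r\in[1,\infty] : G \mbox{ embeds into } \Diff^r_+(M)\}.$$
When nonempty, this is an interval starting at $1$. Its supremum is called the {\em critical regularity} of $G$.

For compact $M$, Kim and Koberda \cite{KK} proved that all the intervals $[1,r]$ and $[1,r)$ with $r$ finite occur for finitely generated groups. Mann and Wolff \cite{MW} later constructed groups of prescribed critical regularity by means of differentiable rigidity. Since $[1,\infty]$ obviously occurs, only one interval is missing. The following two questions are raised at the end of \cite{KK}.

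\vspace{0.3cm}

\noindent{\bf Question 1.} Is there a finitely generated group that embeds into $\Diff^r_+(M)$ for every finite $r$, but not into $\Diff^\infty_+(M)$?

\vspace{0.2cm}

\noindent{\bf Question 2.} For which $r<s$ is there a finitely presented group that embeds into $\Diff^r_+(M)$ but not into $\Diff^s_+(M)$? Can it have higher finiteness properties?

\vspace{0.3cm}

In the examples of \cite{KK}, a single action has all the admissible regularities at once. This cannot happen in Question 1, because an action of class $C^r$ for all $r$ is of class $C^\infty$. As for Question 2, some cases are known in low regularity. For instance, on the interval the Heisenberg group has critical regularity $2$ \cite{CJN}, the group of $4\times4$ integer unitriangular matrices has critical regularity $3/2$ \cite{JNR}, and certain right-angled Artin groups have critical regularity $1$ \cite{KKR}. We know of no earlier example for Question 1, nor for Question 2 with $r\ge2$.

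Our first result answers Question 1.

\vspace{0.3cm}

\noindent{\bf Theorem A.} {\em There is a group $G$ of homeomorphisms of $[0,1]$, generated by three elements, which is topologically conjugate to a subgroup of $\Diff^r_+([0,1])$ for each finite $r$, and which satisfies, for every $M$,}
$$\Reg_M(G)=[1,\infty).$$

\vspace{0.1cm}

Tsuboi \cite{Ts} and Cantwell and Conlon \cite{CC} found codimension-one foliations of class $C^k$ that are not homeomorphic to any foliation of class $C^{k+1}$. Theorem A gives the corresponding statement at infinity.

\begin{coro}\label{fol}
On the product of the circle with the closed orientable surface of genus $3$, there is a codimension-one foliation that is homeomorphic to a $C^r$ foliation for each finite $r$, but to no $C^\infty$ foliation.
\end{coro}

The same method answers Question 2 for all $1\le r<s$. Recall that a group is {\em of type $F_\infty$} if it has a classifying space with finitely many cells in each dimension. Such a group is finitely presented.

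\vspace{0.3cm}

\noindent{\bf Theorem B.} {\em For each $\lambda\in\Z[\sqrt2]$ with $0<\lambda<1$, there is a group $G_\lambda$ of type $F_\infty$ such that, for every $M$,
$$\Reg_M(G_\lambda)=\big[\,1,\ 1+\log_2(1/\lambda)\,\big).$$
Since $\Z[\sqrt2]$ is dense in $\R$, whenever $1\le r<s\le\infty$ some group of type $F_\infty$ embeds into $\Diff^r_+(M)$ but not into $\Diff^s_+(M)$.}

\vspace{0.3cm}

The starting point is an idea from Jorquera's work on entropy \cite{Jo}. He measures the motion inside a wandering interval by counting fundamental domains. By summing the distortion over disjoint images of the interval, he then compares this count with the metric, uniformly along the orbit. We apply this comparison to elements that move each wandering interval of an action of Thompson's group by a prescribed {\em fraction} of a fundamental domain. If such an element is of class $C^r$, the intervals cannot be too short. The conflict between prescribed motion and high tangency to the identity also underlies \cite{CC,KK,Ts}.

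For Theorem A, we let the fractions decay exponentially along each of infinitely many periodic orbits. Class $C^r$ can be reached by making finitely many of these orbits neutral. Class $C^\infty$ would need all of them to be neutral, which the control of distortion forbids. For Theorem B, we take the fractions to be the powers of an algebraic integer, so that they lie in a finitely generated abelian group. We do not know whether the group in Theorem A can be chosen finitely presented.

\section{Some background}

All homeomorphisms below preserve orientation. Let $D$ be the set of dyadic rationals in $(0,1)$. For any dyadic rational $q$, let $\nu(q)$ be the least $n\ge0$ such that $2^nq\in\Z$. A homeomorphism between intervals is {\em dyadic} if it has finitely many break points, all dyadic, and between them has the form $x\mapsto2^nx+q$ with $n\in\Z$ and $q$ dyadic.

Thompson's group $F$ consists of the dyadic homeomorphisms of $[0,1]$. For an open interval $U\subset(0,1)$, let $F_U$ be the subgroup of elements that are the identity outside a compact subset of $U$. We use the following facts (see \cite{CFP}). The group $F$ has two generators and contains no non-abelian free group. Its commutator subgroup $F'$ is simple and equals $F_{(0,1)}$. Every dyadic homeomorphism between compact subintervals of $U$ with dyadic endpoints extends to an element of $F_U$.

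We will also need two theorems on actions.

\vspace{0.15cm}

\noindent -- A group of circle homeomorphisms without non-abelian free subgroups preserves a probability measure (Margulis \cite{Ma}). The rotation number is then a homomorphism, and the commutator subgroup fixes each point in the support of the measure.

\vspace{0.15cm}

\noindent -- If $\rho$ is an action of $F'$ by $C^1$ diffeomorphisms of an open interval $P$ without global fixed points, then there is a continuous monotone surjection $\pi:P\to(0,1)$ such that
\begin{equation}\label{semi}
\pi\circ\rho(g)=g\circ\pi\qquad\mbox{for all } g\in F'.
\end{equation}
This is a case of the theorem of Brum, Matte Bon, Rivas and Triestino \cite{BMRT}: a $C^1$ action on the line, without global fixed points, of a locally moving group is semiconjugate either to the defining action or to a non-faithful one. {\em Locally moving} means that the elements supported in any open interval have no common fixed point in it. The second alternative does not occur for the simple group $F'$, and $\pi$ is continuous and onto because $F'$ acts minimally on $(0,1)$.

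\vspace{0.15cm}

Next, let $B$ be an abelian group of homeomorphisms of an open interval $I$, and suppose that some $h\in B$ satisfies $h(x)>x$ for all $x$. Fix $p\in I$. For $b\in B$, count fundamental domains of $h$ by setting
$$\ell(b)=\lim_{n\to\infty}\frac{k_n}{n},\qquad\mbox{where}\quad h^{k_n}(p)\le b^n(p)<h^{k_n+1}(p).$$
This is the classical translation number, a stable version of the count in \cite{Jo}. It is a homomorphism with $\ell(h)=1$, and $\ell(b)>0$ if and only if $b(x)>x$ for all $x$. The last property determines $\ell$ up to a positive factor.

Finally, we recall the smoothing of $F$ due to Ghys and Sergiescu \cite{GS}, in a form that has wandering intervals.

\begin{dfn}
A $C^\infty$ map $f:\R\to\R$ is {\em admissible} if $f(x+1)=f(x)+2$, if $f$ is the identity on an interval $J=[-\eta,\eta]$ with $0<\eta<1/2$, and if $f'>1$ outside the union of $J+\Z$ and a set that is finite modulo $1$.
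\end{dfn}

Let $\varepsilon>0$, and let $E\subset\R\setminus\Z$ be the lift of a finite (possibly empty) union of periodic orbits of the doubling map of $\R/\Z$. Then there is an admissible $f$ such that
\begin{equation}\label{choice}
f'\le2+\varepsilon,\qquad\mbox{and}\qquad f(p)=2p,\quad f'(p)=1\quad\mbox{for all } p\in E.
\end{equation}
Indeed, take smooth compactly supported functions $\psi_0,\psi_1$ that vanish at $0$ and have derivatives in $[-\varepsilon,1]$, with $\psi_0'=1$ exactly on $[-1,1]$ and $\psi_1'=1$ exactly at $0$. For small $\eta$, put
$$f(x)=2x-\eta\sum_{p\in\Z}\psi_0\Big(\frac{x-p}{\eta}\Big)-\eta\sum_{p\in E}\psi_1\Big(\frac{x-p}{\eta}\Big).$$

For admissible $f$, the uniform limit $\Pi=\lim2^{-n}f^n$ is continuous and non-decreasing. It commutes with $x\mapsto x+1$ and satisfies $\Pi\circ f=2\Pi$. Suppose that a fiber $\Pi^{-1}(x)$ is not a point. Since $f$ does not decrease lengths, the orbit of $x$ under doubling is finite modulo $1$, and $f'\equiv1$ on the fibers over its final cycle. These fibers therefore lie in $J+\Z$. Thus $x$ is dyadic, and $\Pi^{-1}(0)=J$.

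The maps $\gamma(x)=2^nx+q$ form the Baumslag--Solitar group $BS(1,2)$. Sending $x\mapsto2x$ to $f$, and $x\mapsto x+1$ to itself, defines a smooth action $\gamma\mapsto\hat\gamma$ of this group with $\Pi\circ\hat\gamma=\gamma\circ\Pi$. Since $f|_J$ is the identity, $\hat\gamma|_J$ depends only on $q=\gamma(0)$. We denote this restriction by
$$\iota_q:J\to J_q=\Pi^{-1}(q).$$
Extend each $g\in F$ by the identity outside $[0,1]$, and put $\hat g=\hat\gamma$ on $\Pi^{-1}(T)$ whenever $g=\gamma$ on a nondegenerate closed interval $T$. At a break point $q$, the two formulas agree on the whole interval $J_q$. Hence $g\mapsto\hat g$ is a $C^\infty$ action of $F$. It is supported in $[\eta,1-\eta]$, and $\hat g\circ\iota_q=\iota_{g(q)}$.

\section{Some preparation for the two proofs}

Our groups will be subgroups of $\R^D\rtimes F$. Here $\R^D$ is the additive group of functions $a:D\to\R$, and $g^{-1}ag=a\circ g$.

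Fix an admissible $f$, and a $C^\infty$ vector field $X$ on $\R$ that is positive in the interior of $J$ and zero elsewhere. Let $X_q=(\iota_q)_*X$, extended by zero. For $a\in\R^D$, let $\hat a$ be the time-$a(q)$ map of $X_q$ on each $J_q$, $q\in D$, and the identity elsewhere. Together with the maps $\hat g$, this defines a faithful action of $\R^D\rtimes F$ by homeomorphisms supported in $[\eta,1-\eta]$. We call it the {\em model action}.

Up to topological conjugacy, the model action does not depend on $(f,X)$. Given another pair $(\tilde f,\tilde X)$, choose a conjugacy $\psi:J\to\tilde J$ between the flows with $\psi(0)=0$. The map equal to $\tilde\iota_q\psi\iota_q^{-1}$ on each $J_q$, and to $\tilde\Pi^{-1}\Pi$ elsewhere, is an increasing bijection. It fixes $0$ and $1$ and conjugates the two actions.

The regularity of the action does depend on $f$, through the numbers
$$\Lambda(q)=\prod_{i=0}^{\nu(q)-1}\ \max_{J_{2^iq}}f'.$$

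\begin{lem}\label{smooth}
Let $1\le r<\infty$ and $a\in\R^D$. If there are $C>0$ and $0<\theta<1$ such that $|a(q)|\,\Lambda(q)^{r-1}\le C\theta^{\nu(q)}$ for all $q\in D$, then $\hat a$ is a $C^r$ diffeomorphism.
\end{lem}

\begin{proof}
For $q\in\Z$, the field $X_q$ is a translate of $X$. For other $q$, we have $X_q=(X_{2q}\circ f)/f'$. Hence $\|X_q\|_\infty\le\|X\|_\infty$, and for $j\ge1$,
$$X_q^{(j)}=(f')^{j-1}\,X_{2q}^{(j)}\circ f+\sum_{i<j}B_{ij}\,X_{2q}^{(i)}\circ f,$$
where the $B_{ij}$ are bounded functions that depend only on $f$. We claim that
$$\|X_q^{(j)}\|_\infty\le C_j(1+\nu(q))^j\Lambda(q)^{j-1}\qquad\mbox{for } j\ge1.$$
If this holds for the lower orders then, since $\Lambda\ge1$, the formula above gives
$$\frac{\|X_q^{(j)}\|_\infty}{\Lambda(q)^{j-1}}\le\frac{\|X_{2q}^{(j)}\|_\infty}{\Lambda(2q)^{j-1}}+C_j'\,\nu(q)^{j-1}.$$
Iterating $\nu(q)$ times proves the claim.

Interpolating between consecutive orders, we get
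$$\|X_q\|_{C^r}\le C_r(1+\nu(q))^r\Lambda(q)^{r-1}.$$
The supports of the $X_q$ are disjoint, so $\sum_{\nu(q)=n}a(q)X_q$ has $C^r$ norm $O(n^r\theta^n)$. Therefore $\sum_{q\in D}a(q)X_q$ is a $C^r$ vector field, and $\hat a$ is its time-one map.
\end{proof}

We now turn to the obstructions. For a map $\phi$ defined on an interval $L$, we write its displacement and its distortion as
$$\Delta_L(\phi)=\sup_{x\in L}|\phi(x)-x|,\qquad \varkappa(\phi)=\sup_{x,y\in L}\log\frac{\phi'(x)}{\phi'(y)}.$$
An {\em embedding} of intervals will be a $C^1$ map with positive derivative. The next two lemmas bound the displacement from below by the count of fundamental domains, and from above by the regularity.

\begin{lem}\label{lower}
Let $B$, $I$ and $\ell$ be as in Section 2, with $I$ bounded. There is $c_0>0$ such that $\Delta_I(b)\ge c_0\min\{1,|\ell(b)|\}$ for every $b\in B$.
\end{lem}

\begin{proof}
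Passing to $b^{-1}$ if necessary, we may assume that $\ell(b)>0$. For $N=\lfloor1/\ell(b)\rfloor+1$ we have $\ell(h^{-1}b^N)>0$, and so $b^N(p)>h(p)$. Thus $N\Delta_I(b)\ge h(p)-p$, and $c_0=(h(p)-p)/2$ works.
\end{proof}

\begin{lem}\label{upper}
Let $\phi$ be a $C^r$ diffeomorphism of a compact interval $L$, where $1<r<\infty$. There is a constant $C$ such that
$$\Delta_L(\sigma^{-1}\phi\,\sigma)\le Ce^{\varkappa(\sigma)}|\sigma(L)|^{r-1}$$
for every embedding $\sigma:L\to L$ whose image is $\phi$-invariant and contains infinitely many fixed points of $\phi$.
\end{lem}

\begin{proof}
Let $z\in\sigma(L)$ be an accumulation point of fixed points. By Rolle's theorem, $\phi-\mathrm{id}$ vanishes at $z$ together with its derivatives of order at most $\lfloor r\rfloor$. Taylor's formula gives $\Delta_{\sigma(L)}(\phi)\le C'|\sigma(L)|^r$, with $C'$ depending only on $\phi$ and $r$. It remains to note that $\sigma'\ge e^{-\varkappa(\sigma)}|\sigma(L)|/|L|$.
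\end{proof}

To control the distortion below class $C^2$ we use random compositions, following Deroin, Kleptsyn and Navas \cite{DKN}.

\begin{lem}\label{random}
Let $\sigma_0,\sigma_1$ be $C^r$ embeddings, $r>1$, of a compact interval $L$ into itself, whose images have disjoint interiors. Choose $i_1,i_2,\ldots$ independently and uniformly in $\{0,1\}$, and let $\sigma^{(n)}=\sigma_{i_n}\cdots\sigma_{i_1}$. Almost surely, $\varkappa(\sigma^{(n)})$ is bounded and $|\sigma^{(n)}(L)|\to0$. In particular, some composition of $\sigma_0$ and $\sigma_1$ has derivative at most $1/2$ on $L$.
\end{lem}

\begin{proof}
Let $\tau=\min\{1,r-1\}$. The $2^n$ possible images $\sigma^{(n)}(L)$ have disjoint interiors. By concavity, the expectation of $|\sigma^{(n)}(L)|^\tau$ is at most $(2^{-n}|L|)^\tau$. Hence $\sum_{n\ge0}|\sigma^{(n)}(L)|^\tau$ is almost surely finite. Since $\log\sigma_0'$ and $\log\sigma_1'$ are $\tau$-H\"older, a fixed multiple of this sum bounds every $\varkappa(\sigma^{(n)})$.
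\end{proof}

The same summation shows that if a $C^r$ embedding $\sigma:L\to L$ satisfies $\sigma'\le1/2$, then its iterates have uniformly bounded distortion.

We can now find the wandering intervals in an arbitrary faithful action. For an $F$-invariant subgroup $A\subset\R^D$, let $A_0$ be the subgroup generated by the commutators $a-a\circ g$, with $a\in A$ and $g\in F'$. It is $F$-invariant, and each of its elements vanishes near $0$ and $1$.

\begin{prop}\label{structure}
Suppose that $A\rtimes F$ embeds into $\Diff^r_+(M)$, where $1<r\le\infty$, and let $c\in A_0$ be nonzero. Then there are an action $\rho$ of $A_0\rtimes F'$ by $C^r$ diffeomorphisms of an open interval $P$, and a continuous monotone surjection $\pi:P\to(0,1)$ satisfying (\ref{semi}), such that the following holds for every $a\in A_0$ and every open interval $U\subset(0,1)$:
\begin{enumerate}
\item[(i)] $\pi\circ\rho(a)=\pi$;
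\item[(ii)] if $a$ vanishes on $U$, then $\rho(a)$ is the identity on $\pi^{-1}(U)$;
\item[(iii)] if $c$ is an integer multiple of $a-a\circ g$ for some $g\in F_U$, then $\rho(a)$ is not the identity on $\pi^{-1}(U)$.
\end{enumerate}
\end{prop}

\begin{proof}
The group $A\rtimes F$ has no non-abelian free subgroup, and its commutator subgroup contains $A_0\rtimes F'$. If $M$ is the circle, Margulis' theorem thus gives a point fixed by $A_0\rtimes F'$, which we remove. If $M=[0,1]$, we remove the endpoints. In every case we obtain a faithful $C^r$ action $\rho$ of $A_0\rtimes F'$ on $\R$.

\vspace{0.1cm}

\noindent{\em Step 1. Each element of $A_0$ has a fixed point.} Otherwise, there is a nonzero translation number $\ell:A_0\to\R$. Conjugation by $g\in F'$ multiplies $\ell$ by a positive factor, which is $1$ because $F'$ is perfect. For $a\in A$, the map $g\mapsto\ell(a-a\circ g)$ is then a homomorphism from $F'$ to $\R$, so it vanishes. This gives $\ell=0$, a contradiction.

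\vspace{0.1cm}

\noindent{\em Step 2. The choice of $P$.} The function $c$ is not constant, so it does not commute with $F'$. Hence $\rho(c)$ moves some point outside the set of global fixed points of $\rho(F')$. Let $P$ be the component of the complement of this set that contains such a point, and let $\pi$ be given by (\ref{semi}). Preimages of compact sets under $\pi$ are compact.

\vspace{0.1cm}

\noindent{\em Step 3. If $h\in A_0$ vanishes on $U$, or if $h\in F'$ is the identity on $U$, then $\rho(h)$ is the identity on $\pi^{-1}(U)$.} In both cases $h$ commutes with $F_U$. Also, $\rho(h)$ has a fixed point: in the first case by Step 1, and in the second because it preserves a fiber of $\pi$.

Let $V$ be an open interval with dyadic endpoints and closure in $U$, and let $L$ be the closure of $\pi^{-1}(V)$. Take two elements of $F_U$ that map $V$ onto its two halves. Lemma \ref{random} provides $\sigma\in\rho(F_U)$ such that $\sigma(L)\subset L$ and $\sigma'\le1/2$ on $L$. Let $z$ be the fixed point of $\sigma$ in $L$.

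All the points $\rho(h)^n(z)$, $n\in\Z$, are fixed by $\sigma$, with the same derivative. If they were distinct, they would accumulate in $\R$, because $\rho(h)$ has a fixed point. At an accumulation point we would have both $\sigma'=1$ and $\sigma'\le1/2$. Therefore $\rho(h)(z)=z$.

Since $V$ was arbitrary, $\rho(h)$ has fixed points over a dense subset of $U$, and so it preserves each fiber over $U$. In particular, it preserves each $\sigma^n(L)$ and has infinitely many fixed points there. Lemma \ref{upper}, with any finite exponent in $(1,r]$, now gives
$$\Delta_L(\rho(h))=\Delta_L(\sigma^{-n}\rho(h)\sigma^n)\longrightarrow0.$$
This proves Step 3, and hence (ii).

\vspace{0.1cm}

\noindent{\em Step 4. Proof of (i) and (iii).} Let $a\in A_0$ vanish outside a compact interval $T\subset(0,1)$. By Step 3, $\rho(a)$ is the identity on $P\setminus\pi^{-1}(T)$, so it preserves $P$. From now on we restrict $\rho$ to $P$.

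Suppose that $y$ and $\rho(a)(y)$ lie in different fibers. The closed segment $Z$ joining them contains no fixed point of $\rho(a)$. Choose $g\in F'$ sending $T$ into the interior of $\pi(Z)$. The points moved by $\rho(gag^{-1})$ form a nonempty subset of $Z$, which is $\rho(a)$-invariant since $A_0$ is abelian. Its infimum is a fixed point of $\rho(a)$ in $Z$. This contradiction proves (i).

Finally, for $g\in F_U$, Step 3 shows that $\rho(g)$ is supported in $\pi^{-1}(U)$. If $\rho(a)$ is the identity there, then $\rho(a)$ and $\rho(g)$ commute, that is, $\rho(a-a\circ g)$ is trivial. Since $\rho(c)$ is nontrivial on $P$, this proves (iii).
\end{proof}

\begin{nott}
Let $K=(1/4,1/2)$. Fix $s_0,s_1\in F'$ that map $K$ affinely onto its left and right halves, and fix $g_*\in F'$ with $g_*(K)\cap K=\emptyset$. If $a\in A$ vanishes outside $K$, then $a^*=a-a\circ g_*$ lies in $A_0$ and agrees with $a$ on $K$.

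For a binary word $w=w_1\cdots w_n$, let $s_w=s_{w_1}\cdots s_{w_n}$ and $q_w=s_w(3/8)$. The binary expansion of $q_w$ is $0.01w1$. Thus each point of $D\cap K$ equals $q_w$ for exactly one $w$, and $\nu(q_w)=n+3$.

In the setting of Proposition \ref{structure}, we let $L$ be the closure of $\pi^{-1}(K)$, and $\sigma_w=\rho(s_w)|_L$.
\end{nott}

By (i), for $a\in A_0$ the map $\rho(a)$ preserves each $\sigma_w(L)$ and fixes the endpoints of all the fibers. If $\rho$ is of class $C^r$, $1<r<\infty$, Lemma \ref{upper} therefore gives
\begin{equation}\label{main}
\Delta_L\big(\rho(a\circ s_w)\big)\le Ce^{\varkappa(\sigma_w)}|\sigma_w(L)|^{r-1},
\end{equation}
where $C$ depends on $a$ and $r$, but not on $w$.

\section{The proof in the case of infinite critical regularity}

For $k\ge1$, let $u_k$ be the word $0^k1$. Define $\delta\in\R^D$ by
$$\delta(q_w)=2^{-k^2m}\qquad\mbox{if } w=u_k^m \mbox{ with } k,m\ge1,$$
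and $\delta=0$ at all other points. Let $G$ be the group generated by $F$ and $\delta$. It has three generators, and $G=A\rtimes F$, where $A$ is generated by the $F$-translates of $\delta$.

\begin{lem}\label{allr}
For each finite $r$, there is an admissible $f$ for which the model action of $G$ is of class $C^r$.
\end{lem}

\begin{proof}
The point with binary expansion $0.u_ku_ku_k\ldots$ is periodic under doubling and is not dyadic. Let $E$ be the lift of the orbits of these points for $k<10r$, and choose $f$ as in (\ref{choice}) with $f'\le4$. We check that $\delta$ satisfies the hypothesis of Lemma \ref{smooth}.

Let $q=q_w$ with $w=u_k^m$, and let $n=\nu(q)=(k+1)m+3$. Since $n\le5km$, we have $\delta(q)\le2^{-kn/5}$. If $k\ge10r$, then
$$\delta(q)\Lambda(q)^{r-1}\le4^{-rn}\,4^{(r-1)n}=4^{-n}.$$

Now fix one of the finitely many $k<10r$. By (\ref{choice}), $\Pi$ fixes each $p\in E$, and so $\Pi^{-1}(p)=\{p\}$. Since $f'(p)=1$, the maximum of $f'$ on $\Pi^{-1}(x)$ tends to $1$ as $x$ approaches $E$. The binary expansion of $q$ shows that, for $2\le i<n$, the point $2^iq$ is within $2^{-(n-1-i)}$ of $E$. Consequently $\Lambda(q)=e^{o(n)}$ as $m\to\infty$, and
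$$\delta(q)\Lambda(q)^{r-1}\le2^{-n/5}e^{o(n)}.$$
Thus $\hat\delta$ is of class $C^r$, and the lemma follows.
\end{proof}

\noindent{\em Proof of Theorem A.} The model actions are topologically conjugate to one another and have compact support in $(0,1)$. By Lemma \ref{allr}, it only remains to show that $G$ does not embed into $\Diff^\infty_+(M)$. Suppose that it does.

For $k,m\ge1$, let $b_{k,m}=\delta^*\circ s_{u_k}^m\in A_0$. On $K$, this function takes the value $2^{-k^2(m+j)}$ at $q_{u_k^j}$ for $j\ge0$, and vanishes at all other points. Hence
\begin{equation}\label{root}
b_{k,1}=2^{k^2(m-1)}\,b_{k,m}\qquad\mbox{on } K.
\end{equation}
In the interval $U=(11/32,1/2)$, the function $b_{k,1}$ is nonzero only at $3/8$. Choose $g\in F_U$ with $g(7/16)=3/8$. Then
$$c=2^{k^2}(b_{k,1}-b_{k,1}\circ g)=\mathbf 1_{\{3/8\}}-\mathbf 1_{\{7/16\}}$$
is a nonzero element of $A_0$ that does not depend on $k$. Apply Proposition \ref{structure} with this $c$ and $r=\infty$. By (iii),
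\begin{equation}\label{nontrivial}
\Delta_L(\rho(b_{k,1}))>0\qquad\mbox{for every } k\ge1.
\end{equation}

The intervals $\sigma_0^j\sigma_1(L)$, $j\ge0$, have disjoint interiors, so their lengths tend to zero. The classical summation over disjoint intervals, as in \cite{Jo,Sa}, gives
$$\varkappa(\sigma_0^k\sigma_1)\le\mathrm{var}(\log\sigma_0')+\mathrm{var}(\log\sigma_1')\qquad\mbox{for all } k,$$
where $\mathrm{var}$ is the total variation on $L$. We may therefore fix $k$ so large that $\sigma_{u_k}=\sigma_0^k\sigma_1$ has derivative at most $1/2$ on $L$. Its iterates have bounded distortion, and $|\sigma_{u_k}^m(L)|\le2^{-m}|L|$.

Since $\rho$ is of class $C^\infty$, we may use (\ref{main}) with $a=\delta^*$ and exponent $k^2+2$. This yields
$$\Delta_L(\rho(b_{k,m}))\le C\,2^{-(k^2+1)m},$$
with $C$ independent of $m$. By (\ref{root}) and (ii), the restriction of $\rho(b_{k,1})$ to $L$ is the iterate of order $2^{k^2(m-1)}$ of $\rho(b_{k,m})$. Thus
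$$\Delta_L(\rho(b_{k,1}))\le2^{k^2(m-1)}\Delta_L(\rho(b_{k,m}))\le C\,2^{-m}$$
for every $m$. This contradicts (\ref{nontrivial}). $\hfill\square$

\vspace{0.3cm}

\noindent{\em Proof of Corollary \ref{fol}.} Let $G$ act on the circle obtained by identifying $0$ and $1$. The fundamental group of the surface of genus $3$ maps onto the free group of rank $3$, and hence onto $G$. The suspension of this action is a foliated circle bundle, which is trivial as a bundle because there is a global fixed point. Conjugate actions have homeomorphic suspensions, so the foliation is homeomorphic to a $C^r$ one for each finite $r$.

If it were homeomorphic to a $C^\infty$ foliation, the transverse coordinates of the latter would give a $G$-invariant $C^\infty$ atlas on a fiber. Then $G$ would embed into $\Diff^\infty_+(\mathrm S^1)$, contrary to Theorem A. $\hfill\square$

\section{The proof in the finitely presented case}

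Let $R=\Z[\sqrt2]$, and fix $\lambda\in R\cap(0,1)$. Let $E_n$ be the group of $R$-valued functions on the dyadic points of $(0,n)$ that have the form $q\mapsto t_i\lambda^{\nu(q)}$, with $t_i\in R$, on each interval $(i-1,i)$. The values at the integers are unrestricted, so $E_n\cong R^{2n-1}$. For a dyadic homeomorphism $v:[0,1]\to[0,n]$, put
$$A_v=\{e\circ v: e\in E_n\}\subset\R^D.$$
We call $n$ the {\em height} of $v$.

A {\em splitting} of $v$ is its composition with the map $[0,n]\to[0,n+1]$ that has slope $2$ on one interval $[i-1,i]$ and slope $1$ elsewhere. Write $v\le v'$ if $v'$ arises from $v$ by successive splittings. These splittings are recorded by a unique binary forest, whose leaves correspond to the unit intervals in the range of $v'$. The order is directed, because each $v$ lies below $x\mapsto2^Nx$ for all large $N$.

A splitting replaces the coordinate $t_i$ of a function by the three coordinates $(\lambda t_i,\lambda t_i,\lambda t_i)$. Hence $v\le v'$ implies $A_v\subset A_{v'}$, and $A=\bigcup_vA_v$ is an $F$-invariant subgroup of $\R^D$. We define
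$$G_\lambda=A\rtimes F.$$
This is a Thompson group with labels, close to those of Tanushevski \cite{Ta} and of Witzel and Zaremsky \cite{WZ}. The next proof follows Brown's method \cite{Br}.

\begin{prop}\label{finite}
The group $G_\lambda$ is of type $F_\infty$.
\end{prop}

\begin{proof}
We use the following criterion \cite[Corollary 3.3]{Br}. Let a group act on a contractible complex with cell stabilizers of type $F_\infty$. Suppose that the complex is an increasing union of invariant cocompact subcomplexes $Y_n$, and that the connectivity of the pairs $(Y_n,Y_{n-1})$ tends to infinity. Then the group is of type $F_\infty$.

Let $\mathcal P$ be the set of pairs $(v,a+A_v)$ with $a\in A$, ordered by $\le$ in the first entry and by inclusion in the second. This poset is directed, so its order complex is contractible. The group $A$ acts on $\mathcal P$ by translating the cosets, and $g\in F$ acts by precomposing both entries with $g^{-1}$.

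The resulting action of $G_\lambda$ is transitive on the elements of each height. The stabilizer of $(v,a+A_v)$ is the finitely generated free abelian group $A_v$, which also fixes every larger element. Above a given element there are only finitely many elements of each height. Thus the simplex stabilizers are of type $F_\infty$, and the subcomplex $Y_n$ spanned by the elements of height at most $n$ is cocompact.

One obtains $Y_n$ from $Y_{n-1}$ by coning off the sets $\mathcal P_{<x}$, for $x$ of height $n$. It suffices to show that the connectivity of $\mathcal P_{<x}$ tends to infinity with $n$. We may take $x=(v,A_v)$.

Let $S\subset\{1,\ldots,n-1\}$ contain no two consecutive integers. Let $v_S\le v$ be obtained by merging $[i-1,i]$ with $[i,i+1]$ for each $i\in S$. Then
$$A_v/A_{v_S}=Q^S,\qquad\mbox{where}\quad Q=R^3/\{(\lambda t,\lambda t,\lambda t):t\in R\}.$$
In particular, the maximal elements of $\mathcal P_{<x}$ correspond to the pairs $(i,\xi)$ with $1\le i<n$ and $\xi\in Q$.

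Suppose that two distinct maximal elements $(i,\xi)$ and $(j,\xi')$ have a common lower bound $(u,a+A_u)$. Then $i\ne j$, since $a$ determines the cosets. Moreover $|i-j|\ge2$, since a leaf of the forest from $u$ to $v$ has at most one sibling. Conversely, for $S$ as above, a family $(i,\xi_i)_{i\in S}$ has a greatest lower bound, namely $v_S$ with the coset $(\xi_i)\in Q^S$.

We cover $\mathcal P_{<x}$ by the cones below its maximal elements. By the nerve lemma, it is homotopy equivalent to the complex $N_n$ whose vertices are the pairs $(i,\xi)$, and whose simplices are the sets of vertices with indices $i$ pairwise at distance at least $2$.

Let $n\ge5$. The star of one vertex of index $1$ is contractible, and it contains every simplex whose indices are all at least $3$. The remaining vertices have index $1$ or $2$ and are pairwise non-adjacent. Their links lie in this star and are copies of $N_{n-2}$ or $N_{n-3}$. Hence $N_n$ is homotopy equivalent to a wedge of suspensions of these complexes. Since $N_n$ is nonempty for $n\ge2$, induction shows that it is $(k-1)$-connected for $n\ge3k+2$.
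\end{proof}

\noindent{\em Proof of Theorem B.} Let $r_\lambda=1+\log_2(1/\lambda)$. Every $a\in A$ satisfies $|a(q)|\le C_a\lambda^{\nu(q)}$ for some constant $C_a$. Given $1\le r<r_\lambda$, choose $\varepsilon>0$ such that $\lambda(2+\varepsilon)^{r-1}<1$, and an admissible $f$ with $f'\le2+\varepsilon$. By Lemma \ref{smooth}, the model action of $G_\lambda$ is of class $C^r$. Thus $[1,r_\lambda)\subset\Reg_M(G_\lambda)$.

Suppose now that $G_\lambda$ embeds into $\Diff_+^{r_\lambda}(M)$. For $t\in R$, let $a_t\in A$ be equal to $t\lambda^{\nu(q)}$ on $K$ and to zero elsewhere. The map $t\mapsto a_t^*$ is a homomorphism from $R$ to $A_0$, and for each word $w$ of length $n$,
\begin{equation}\label{self}
a_1^*\circ s_w=a^*_{\lambda^n}\qquad\mbox{on } K.
\end{equation}
Choose $g\in F_K$ with $g(7/16)=3/8$. The function $c=a_1^*-a_1^*\circ g$ takes the value $\lambda^4-\lambda^3\ne0$ at $7/16$. Apply Proposition \ref{structure} with this $c$. By (iii), $\rho(a_1^*)$ is not the identity on $L$.

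We first count fundamental domains. Let $I$ be a component of the set of points of $L$ that are moved by some $\rho(a_t^*)$. One of the two commuting generators $\rho(a_1^*)$, $\rho(a_{\sqrt2}^*)$ has no fixed point in $I$. Otherwise, iterating the second (or its inverse) on a fixed point of the first would produce a common fixed point in $I$. The translation number on $I$ therefore defines a nonzero additive map $\ell:R\to\R$.

Write $\ell(t)=\alpha t+\beta\bar t$, where $\bar t$ is the Galois conjugate of $t$. Since $\lambda\bar\lambda$ is a nonzero integer, $|\bar\lambda|>1$. If $\beta\ne0$, then $|\ell(\lambda^n)|\to\infty$. If $\beta=0$, then $\ell(\lambda^n)=\alpha\lambda^n$ with $\alpha\ne0$. In both cases, Lemma \ref{lower} gives $c_1>0$ such that, for large $n$,
\begin{equation}\label{count}
\Delta_L(\rho(a^*_{\lambda^n}))\ge c_1\lambda^n=c_1\,2^{-n(r_\lambda-1)}.
\end{equation}

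Next, let $\sigma^{(n)}$ be the random compositions of Lemma \ref{random}. Almost surely they have bounded distortion. By (ii), (\ref{self}) and (\ref{main}), the left side of (\ref{count}) is then at most a constant times $|\sigma^{(n)}(L)|^{r_\lambda-1}$. So $2^n|\sigma^{(n)}(L)|$ stays away from zero. By bounded distortion, the same holds for $2^n|\sigma^{(n)}(I')|$, for any fixed nondegenerate interval $I'\subset L$. Summing over $n$ and taking the expectation, we obtain
\begin{equation}\label{diverge}
\sum_w|\sigma_w(I')|=\infty,
\end{equation}
where $w$ runs over all finite binary words.

Finally, we choose $I'$ with disjoint images. By (i), $I$ lies in the fiber over some $x\in K$. The map inverse to $s_0|_K$ and $s_1|_K$ is injective on its periodic points, and it sends both $s_0(x)$ and $s_1(x)$ to $x$. Hence one of these two points, say $x'=s_i(x)$, is not fixed by $s_u$ for any nonempty word $u$. The intervals $s_w(K)$ and $s_{w'}(K)$ meet only when one word is a prefix of the other, so the points $s_w(x')$ are pairwise distinct.

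For $I'=\sigma_i(I)$, the intervals $\sigma_w(I')$ thus lie in distinct fibers, and their total length is at most $|L|$. This contradicts (\ref{diverge}). Therefore $\Reg_M(G_\lambda)=[1,r_\lambda)$, and Proposition \ref{finite} completes the proof. $\hfill\square$

\end{document}
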